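\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\smallskip\noindent{\bf Proof: }}
{\qquad\rule{2mm}{2mm}\smallskip}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\val}{{\rm val}}
\newcommand{\red}{{\rm red}}
\newcommand{\blue}{{\rm blue}}

\title{Smaller palettes for 2-colorable hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We lower, for every $r\ge 3$, the number of colors with which a 2-colorable
$r$-uniform hypergraph on $n$ vertices can be colored in randomized polynomial
time:
\begin{itemize}
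\item For $r=3$, $O(n^{0.183})$ colors suffice. The best previous bound,
  $\Ot(n^{1/5})$, was obtained by Krivelevich, Nathaniel and Sudakov in 2001.
\item For $r\ge 4$ and every fixed $\eps>0$, $O(n^{1-1/(r-1)+\eps})$ colors
  suffice. The best previous bound, $\Ot(n^{1-1/r})$, was obtained in 1996 by
  Alon, Kelsen, Mahajan and Ramesh, and by Chen and Frieze. For $r=4$ the
  exponent drops from $3/4$ to $2/3+\eps$.
\end{itemize}
Both algorithms share a feature with the graph algorithm of Halperin, Nathaniel and Zwick:
a large neighborhood satisfies a stronger promise than the whole input, and so
yields a large independent set. For the first result we add an entropy argument
showing that, when no such neighborhood exists, Gaussian rounding does better
than the union bound predicts. For the second we show how to merge many
neighborhoods into a single independent set.
\end{abstract}

\section{Introduction}

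\begin{table}[t]
\renewcommand{\arraystretch}{1.5}
\begin{center}
\begin{tabular}{||l|c|c|c|c|c||}\hline\hline
{\bf Algorithm} & $r=3$ & $r=4$ & $r=5$ & $r=6$ & $r=7$\\ \hline\hline
Alon {\em et al.\/} \cite{AKMR96}; Chen, Frieze \cite{CF96}
  & $2/9\approx0.222$ & $3/4$ & $4/5$ & $5/6$ & $6/7$\\ \hline
Krivelevich, Sudakov \cite{KS03} & $9/41\approx0.220$ & & & & \\ \hline
Krivelevich, Nathaniel, Sudakov \cite{KNS01} & $1/5$ & & & & \\ \hline
This paper & $0.183$ & $2/3$ & $3/4$ & $4/5$ & $5/6$\\ \hline
\end{tabular}
\end{center}
\caption{\label{T-exp} Exponents of $n$ in the number of colors used on
2-colorable $r$-uniform hypergraphs. For $r\ge4$, an arbitrarily small $\eps>0$
should be added in the last row.}
\end{table}

A coloring of the vertices of a hypergraph is {\em proper\/} if no edge is
monochromatic, and a set of vertices is {\em independent\/} if it contains no
edge. Deciding whether a 3-uniform hypergraph has a proper 2-coloring is
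NP-complete (Lov\'asz \cite{Lov73}), and coloring a 2-colorable one with any
constant number of colors is NP-hard (Dinur, Regev and Smyth \cite{DRS05}). On
the algorithmic side, Alon, Kelsen, Mahajan and Ramesh \cite{AKMR96} and Chen
and Frieze \cite{CF96} color 2-colorable $r$-uniform hypergraphs on $n$ vertices
with $\Ot(n^{1-1/r})$ colors. For $r=3$ they reach $\Ot(n^{2/9})$, using the
semidefinite programming method of Karger, Motwani and Sudan \cite{KMS98}.
Krivelevich and Sudakov \cite{KS03} lowered this to $\Ot(n^{9/41})$, and
Krivelevich, Nathaniel and Sudakov \cite{KNS01} to $\Ot(n^{1/5})$.

As far as we know, neither the exponent $1/5$ nor the exponents $1-1/r$ have
been improved since. The former is quoted as the record in the recent paper of
Bhangale, Krishna Priya and Rubin-Toles \cite{BKR26}. Over the same period the
bound for 3-colorable graphs was improved many times. Arora, Chlamt\'a\v{c} and
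Charikar \cite{ACC06} introduced the method of Gaussian covers for that problem.
Its recent developments by Bansal, Huang and Lee \cite{BHL26}, Narang and Tang
\cite{NT26}, Makarychev and Makarychev \cite{MM26} and others led to the
$O(n^{0.1537})$ bound of Deguchi, Kawarabayashi, Yoneda and Yoneda
\cite{DKYY26}.

We show that all the hypergraph exponents can be lowered (see
Table~\ref{T-exp}). A related approach appears in the work of Halperin, Nathaniel and
Zwick \cite{HNZ02} on $k$-colorable graphs. When the degrees are too high for
direct rounding, they use the tools of Blum \cite{Blu94} to locate, within
neighborhoods, a large set that satisfies a stronger promise than the input.
They extract an independent set from it by an extension of a technique of Alon
and Kahale \cite{AK98}. They also sharpen the analysis of the rounding itself,
by testing the Gaussian vector in two orthogonal directions instead of one. These
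ideas have loose analogues in our arguments for hypergraphs, which \cite{HNZ02} mentions only as a
related topic.

For $r=3$, the sets with a stronger promise are spherical caps around the
vectors of a semidefinite relaxation. Sets of this kind already underlie the
$\Ot(n^{1/5})$ bound of \cite{KNS01}. What is new is our use of the fact that
all the caps are small. Suppose that rounding with a Gaussian vector $g$ fails
because it selects many edges $\{u,v,w\}$. Replace $w$ by another vertex $w^*$
that completes $u,v$ to an edge. If $w^*$ is typically well aligned with $g$,
then the pair $u,v$ is too rare to account for the failure. If it is not, then
$w^*$ is a very unusual member of the cap around $w$, and there are too few such
vertices. Making this precise gives an $O(n^{0.183})$-coloring.

For $r\ge4$ our algorithm is combinatorial. If $r-1$ vertices are all red, then
the vertices that complete them to an edge are all blue, and hence independent.
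The algorithms of \cite{AKMR96,CF96} profit from such a set only if it is as
large as the independent set they are looking for. We take the union of many
small sets of this kind, each forced by a constant number of guesses. The
guesses have to be consistent with one another, and they can conflict only if a
few of them together force a much larger set. In that case we use the larger
sets instead. This can happen only a bounded number of times, and we end with an
$O(n^{1-1/(r-1)+\eps})$-coloring.

Section~\ref{S-caps} describes the rounding procedure and applies it to caps.
Section~\ref{S-refined} contains the new analysis of this procedure.
Section~\ref{S-tools} develops the combinatorial tools needed for $r\ge4$. The
two algorithms are assembled in Section~\ref{S-alg}, and Section~\ref{S-concl}
lists some questions that remain open.

\section{Large independent sets in spherical caps}
\label{S-caps}

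In this section and the next, $\cH=(V,E)$ is a 3-uniform hypergraph on $n$
vertices. We use the standard relaxation.

\begin{definition}[\cite{AKMR96,CF96}]
A {\em vector 2-coloring\/} of $\cH$ assigns a unit vector $x_v\in\R^n$ to each
$v\in V$ so that $\|x_u+x_v+x_w\|=1$ for every $\{u,v,w\}\in E$.
\end{definition}

A proper 2-coloring gives a vector 2-coloring in which all vectors are $\pm x$
for one unit vector $x$. A vector 2-coloring can therefore be found by
semidefinite programming whenever $\cH$ is 2-colorable.\footnote{The constraints
can be met only up to an additive error, say $2^{-n}$. To absorb it, replace
$1/3$ by $1/3-1/n$ in Definition~\ref{D-spread} and in the corresponding uses of
Lemma~\ref{L-cap}. The bound of that lemma changes by a constant factor, and the
inequalities of Section~\ref{S-refined} change by $o(1)$.} The three inner
products within an edge add up to $-1$, so one of them is at most $-1/3$.

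Our rounding procedure is that of \cite{KMS98}, with the edges removed by a
maximal matching as in \cite{ACC06}. It receives a set $U\subseteq V$, unit
vectors $y_v$ for $v\in U$, and a threshold $c\ge0$. It draws a standard
Gaussian vector $g$ and lets $C=\{v\in U\mid g\cdot y_v>c\}$. Scanning the edges
in a fixed order, it greedily builds a maximal family $M(g)$ of disjoint edges
contained in $C$. It returns the vertices of $C$ that $M(g)$ does not cover,
which form an independent set. Let $N(c)$ be the probability that a standard
normal variable exceeds $c$. The expected size of the output is
\begin{equation}\label{E-size}
|U|\,N(c)-3\,\E|M(g)|\;.
\end{equation}
We use two standard facts: $N(c)=\Theta({\rm e}^{-c^2/2}/(1+c))$, and
$N(c)\,{\rm e}^{c^2/2}$ is decreasing for $c\ge0$.

Vectors that lean in a common direction form a better solution once that
direction is projected out. This is the mechanism of
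\cite{KMS98,AK98,HNZ02} for graphs, and \cite{KNS01} contains a closely related
result for 3-uniform hypergraphs with very large independent sets. We need the
following form.

\begin{lemma}\label{L-cap}
Let $(x_v)$ be a vector 2-coloring of $\cH$, let $z$ be a unit vector, and let
$0<b\le1/3$. If $U$ is a set of $m\ge2$ vertices with $x_u\cdot z\ge b$ for all
$u\in U$, then an independent set of expected size
$\Omega(m^{(3+9b^2)/4}/\sqrt{\log m})$ can be found in polynomial time.
\end{lemma}

\begin{proof}
Put $b_u=x_u\cdot z$, take orthonormal vectors $e_u$ in new dimensions, and
define the unit vectors
$$y_u=\frac{x_u-b_uz+\sqrt{b_u^2-b^2}\;e_u}{\sqrt{1-b^2}}\;.$$
For an edge $\{u,v,w\}\subseteq U$ we have
$$(1-b^2)\|y_u+y_v+y_w\|^2
 =1-(b_u+b_v+b_w)^2+b_u^2+b_v^2+b_w^2-3b^2\le1-9b^2\;.$$
Round these vectors with $c^2=\frac12(1-9b^2)\ln m$. An edge can lie in $C$ only
if $g\cdot(y_u+y_v+y_w)>3c$. For $b=1/3$ this never happens. For $b<1/3$ it
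happens with probability at most $N(c')$, where
$$c'^2=9c^2\,\frac{1-b^2}{1-9b^2}=c^2+4\ln m\;,$$
so $N(c')\le N(c)/m^2$. As $U$ contains at most $m^3/6$ edges, (\ref{E-size}) is
at least $mN(c)/2$, which is of the required order.
\end{proof}

\section{A refined analysis of the rounding procedure}
\label{S-refined}

Fix $\alpha=0.1828$. Lemma~\ref{L-cap} will dispose of every vector 2-coloring
that is not of the following kind.

\begin{definition}\label{D-spread}
A vector 2-coloring is {\em spread\/} if, for every $v\in V$,
\begin{enumerate}
\item[(i)] at most $n^{1-\alpha}$ vertices $u$ satisfy $x_u\cdot x_v\le-1/3$,
\item[(ii)] at most $n^{1-\alpha}$ vertices $u$ satisfy $x_u\cdot x_v\ge1/3$, and
\item[(iii)] at most $n^{1-2\alpha/5}$ vertices $u$ satisfy $x_u\cdot x_v\ge1/4$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T-round}
Let $n$ be sufficiently large and let $c=\sqrt{2\alpha\ln n}$. When applied to a
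spread vector 2-coloring, with $U=V$ and threshold $c$, the rounding procedure
returns an independent set of expected size at least
$nN(c)/2=\Omega(n^{1-\alpha}/\sqrt{\log n})$.
\end{theorem}

The earlier analyses bound the expected number of edges inside $C$. We bound
only the number of {\em disjoint\/} edges, and we do this through entropy. We
write $H(\cdot)$ for entropy with natural logarithms, $\gamma$ for the standard
Gaussian measure, and $\|\Sigma\|$ for the largest eigenvalue of a covariance
matrix $\Sigma$. Two lemmas are needed. The first is a case of the
Donsker--Varadhan inequality, and it takes the place of the union bound.

\begin{lemma}\label{L-info}
Let $g$ be a random vector and $Y$ a random variable with finitely many values.
Suppose that $(g,Y)$ has a bounded density $f$ with respect to the product of
$\gamma$ and the counting measure. Then, for every vector valued function
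$\varphi$,
$$\E\Bigl[g\cdot\varphi(Y)-\tfrac12\|\varphi(Y)\|^2\Bigr]
 \;\le\;H(Y)+\E\ln f(g,Y)\;.$$
\end{lemma}

\begin{proof}
Let $p(y)=\Pr[Y=y]$. The left side minus the right side equals $\E\ln Z$, where
$Z=p(Y)\,{\rm e}^{g\cdot\varphi(Y)-\|\varphi(Y)\|^2/2}/f(g,Y)$. We have
$$\E Z\;\le\;\sum_yp(y)\int{\rm e}^{g\cdot\varphi(y)-\|\varphi(y)\|^2/2}
 \,d\gamma(g)\;=\;1\;,$$
so $\E\ln Z\le0$ by Jensen's inequality.
\end{proof}

The second lemma says that a little conditioning removes all the large
eigenvalues of a covariance matrix. This is the idea behind correlation rounding
(Barak, Raghavendra and Steurer \cite{BRS11}, Raghavendra and Tan \cite{RT12}).
The short proof is given in Appendix~\ref{A-pin}.

\begin{lemma}\label{L-pin}
Let $X$ be a random unit vector with finitely many values and let $k\ge1$ be an
integer. There is a function $K$ of $X$, with at most $(2k+1)^k$ values, such
that $\E\|{\rm Cov}(X\mid K)\|\le2/k$.
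\end{lemma}

\begin{proof}
{\bf (of Theorem~\ref{T-round})}\quad
Put $h=1/\alpha=5.4704\ldots$ and $a=c^2/2$, so that $\ln n=ah$. All $o(1)$
terms tend to $0$ with $n$, uniformly over hypergraphs. By (\ref{E-size}), it is
enough to derive a contradiction from the assumption $\E|M(g)|>nN(c)/6$.

Write each edge, once and for all, as an ordered triple $(u,v,w)$ with
$x_u\cdot x_v\le-1/3$. Consider a random pair $(g,e)$, where $e=(u,v,w)$ is an
edge, whose density with respect to $\gamma$ and the counting measure is
proportional to the indicator of $e\in M(g)$. Under this distribution $g$ is no
longer Gaussian, and each of $g\cdot x_u$, $g\cdot x_v$, $g\cdot x_w$ exceeds
$c$.

Let $k=\lceil\sqrt{\ln n}\,\rceil$. For each value of $(u,v)$, apply
Lemma~\ref{L-pin} to the conditional distribution of $x_w$, and let $P=(u,v,K)$.
Thus $P$ is a function of $e$. By (i), and as $(2k+1)^k=n^{o(1)}$, it takes at
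most $n^{2-\alpha+o(1)}$ values. Let
$$\bar x=\E[x_w\mid P]\;,\qquad\Sigma={\rm Cov}(x_w\mid P)\;.$$
With probability at least $1/2$ we have $\|\Sigma\|\le4/k$. Hence there is an
event of probability at least $1/(2k)$, determined by $P$, on which
$\|\Sigma\|\le4/k$ and $\|\bar x\|^2$ lies in a fixed interval of length $1/k$.
From now on we condition on this event. The distribution of $w$ given $P$ is not
affected. The density of $(g,e)$ now takes only the values $0$ and $1/\mu$,
where $\mu\ge nN(c)/(12k)$, so that
\begin{equation}\label{E-mu}
\ln\mu\;\ge\;a\,(h-1-o(1))\;.
\end{equation}

Draw a vertex $w^*$ from the distribution of $w$ given $P$, independently of
$(g,e)$ given $P$. The argument depends on three numbers:
$$q=\E\|\bar x\|^2=\E[x_w\cdot x_{w^*}]\;,\qquad
\beta=\frac{\E[g\cdot\bar x]}{c}=\frac{\E[g\cdot x_{w^*}]}{c}\;,\qquad
\tau=\frac{H(w\mid P)}{a}\;.$$
Let $\eta=k^{-1/3}=o(1)$. Put $\kappa=1$ if $q>\frac13+\eta$, put
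$\kappa=\frac25$ if $\frac14+\eta<q\le\frac13+\eta$, and put $\kappa=0$
otherwise.

\begin{claim}\label{C-cap}
$H(w^*\mid w)\le a\,(h-\kappa+o(1))$.
\end{claim}

\begin{proof}
Given $P$, the product $x_w\cdot x_{w^*}$ has mean $\|\bar x\|^2\ge q-1/k$ and
variance
$$2\,\bar x^{\top}\Sigma\,\bar x+{\rm tr}\,\Sigma^2\le3\|\Sigma\|\le12/k\;.$$
By Chebyshev's inequality, it is at least $q-\eta$ with probability $1-o(1)$. By
(ii) and (iii), $w^*$ then belongs to a set of size at most $n^{1-\kappa\alpha}$
that depends only on $w$. Therefore
$H(w^*\mid w)\le\ln2+(1-\kappa\alpha)\ln n+o(\ln n)$.
\end{proof}

\begin{claim}\label{C-three}
For all fixed $\lambda,\nu\ge0$,
\begin{align}
2\lambda(2+\beta)-\lambda^2q&\;\le\;h+o(1)\;,\label{E-pair}\\
2\lambda(2+\beta)+2\nu(1-\beta)-\lambda^2q-\nu^2(1-q)
 &\;\le\;h+\tau+o(1)\;,\label{E-edge}\\
2\lambda-2\nu\beta-\lambda^2-\nu^2+2\lambda\nu q
 &\;\le\;h+1-\kappa-\tau+o(1)\;.\label{E-twin}
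\end{align}
\end{claim}

\begin{proof}
Split the unit vector $x_u+x_v+x_w$ into $s=x_u+x_v+\bar x$ and $s'=x_w-\bar x$.
The first part is determined by $P$, and the second has mean zero given $P$.
Hence $\E[s\cdot s']=0$, $\E\|s'\|^2=1-q$ and $\E\|s\|^2=q$. Also,
$\E[g\cdot s]\ge(2+\beta)c$ and $\E[g\cdot s']\ge(1-\beta)c$. We apply
Lemma~\ref{L-info} three times, each time dividing by $a=c^2/2$.

First take $Y=P$ and $\varphi=c\lambda s$. At most one edge of $M(g)$ contains a
given vertex, so the density of $(g,P)$ is at most $1/\mu$. As
$H(P)\le a(2h-1+o(1))$, (\ref{E-mu}) gives $H(P)-\ln\mu\le a(h+o(1))$. This
proves (\ref{E-pair}).

Next take $Y=e$ and $\varphi=c(\lambda s+\nu s')$. The density is again at most
$1/\mu$, and $H(e)=H(P)+a\tau$. This proves (\ref{E-edge}).

Finally take $Y=(w,w^*)$ and $\varphi=c(\lambda x_w-\nu x_{w^*})$. The left side
in Lemma~\ref{L-info} is at least $a$ times the left side of (\ref{E-twin}). As
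$M(g)$ is a matching, $g$ and $w$ determine $e$, and with it $P$. So, on its
support, the density of $(g,w,w^*)$ is $p(w^*\mid P)/\mu$, where
$p(\cdot\mid P)$ is the distribution of $w$ given $P$. The expected logarithm of
this density is $-a\tau-\ln\mu$. By Claim~\ref{C-cap} and (\ref{E-mu}), the
right side in Lemma~\ref{L-info} is at most
$$\ln n+H(w^*\mid w)-a\tau-\ln\mu\;\le\;a\,(h+1-\kappa-\tau+o(1))\;.$$
This proves (\ref{E-twin}).
\end{proof}

It remains to show that these inequalities are inconsistent. We omit the $o(1)$
terms. Suppose first that $q>\frac13+\eta$, so that $\kappa=1$. Take
(\ref{E-pair}) with $\lambda=3.2$, multiplied by $3/8$, then (\ref{E-edge}) with
$\lambda=\nu=3$, and then (\ref{E-twin}) with $\lambda=1.6$ and $\nu=1.2$:
\begin{align*}
4.8+2.4\beta-3.84q&\;\le\;\tfrac38h\;,\\
9&\;\le\;h+\tau\;,\\
-0.8-2.4\beta+3.84q&\;\le\;h-\tau\;.
\end{align*}
Their sum is $13\le\frac{19}{8}h$. This is false, as $\frac{19}{8}h<12.993$.

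Suppose now that $q\le\frac13+\eta$. Take (\ref{E-edge}) with $\lambda=3.8$ and
$\nu=2.6$, and (\ref{E-twin}) with $\lambda=1.4$ and $\nu=1.2$:
\begin{align*}
13.64+2.4\beta-7.68q&\;\le\;h+\tau\;,\\
-0.6-2.4\beta+3.36q&\;\le\;h+1-\kappa-\tau\;.
\end{align*}
Their sum gives $12.04-4.32q+\kappa\le2h<10.941$. If $q\le\frac14+\eta$, the
left side is at least $10.96-o(1)$. Otherwise $\kappa=\frac25$, and it is at
least $11-o(1)$. Both cases are impossible for large $n$, and the theorem
follows.
\end{proof}

For comparison, the inequality $9\le h+\tau$, together with a bound
$\tau\le h-1$ on the number of completions of a pair, gives only $h\ge5$. This
is the exponent $1/5$. The gain comes from (\ref{E-pair}) and (\ref{E-twin}).

\section{Sets forced by a few guesses}
\label{S-tools}

We turn to 2-colorable $r$-uniform hypergraphs with $r\ge4$. Fix
$0<\eps<1/(r-1)$, and let $d=\lceil1/\eps\rceil+1$ and $L=r^d+r$.

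A {\em literal\/} is a pair $(v,\red)$ or $(v,\blue)$ with $v\in V$. We begin by
running the usual local consistency algorithm (see Atserias and Dalmau
\cite{AD22} for its use in approximate coloring). List all sets of at most $L$
literals that give no vertex two colors and make no edge monochromatic. As long
as possible, delete a set $\sigma$ from the list if one of its subsets is
missing, or if $|\sigma|<L$ and there is a vertex $v$ for which both
$\sigma\cup\{(v,\red)\}$ and $\sigma\cup\{(v,\blue)\}$ are missing. This takes
$n^{O(L)}$ time. Call the surviving sets {\em feasible}, and all other sets of
literals {\em infeasible}.

Restrictions of a proper 2-coloring are never deleted, so $\emptyset$ is
feasible. Subsets of feasible sets are feasible, and a feasible set with fewer
than $L$ literals has a feasible extension to any vertex. The result does not
depend on the order of the deletions, so it is invariant under exchanging the
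two colors. For a feasible $\sigma$ with $|\sigma|<L$, let
$$R(\sigma)=\{v\in V\mid\sigma\cup\{(v,\blue)\}\mbox{ is infeasible}\}$$
be the set of vertices that $\sigma$ forces to be red, and define $B(\sigma)$
symmetrically. These sets can only grow when $\sigma$ grows. They play the role
that common neighborhoods play in \cite{Blu94,HNZ02,AKMR96,CF96}.

\begin{lemma}\label{L-union}
Let $\sigma_1,\ldots,\sigma_k$ have at most $r^{d-1}$ literals each. If every
union of at most $r$ of them is feasible, then
$R(\sigma_1)\cup\cdots\cup R(\sigma_k)$ is independent.
\end{lemma}

\begin{proof}
An edge inside this set would be contained in $R(\sigma)$, where $\sigma$ is a
union of at most $r$ of the $\sigma_i$. As $|\sigma|\le L-r$, we can extend
$\sigma$ feasibly to all the vertices of the edge. They all become red, which is
impossible.
\end{proof}

We want sets $\sigma$ that force many vertices, but we also want much freedom in
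choosing them, so that conflicts are unlikely. The next definition measures both
at once.

\begin{definition}
Let $U\subseteq V$ and let $1\le\rho\le|U|$ be an integer. For a feasible
$\sigma$ with $|\sigma|+j\le r^d$, define $\val_j^{U,\rho}(\sigma)$ as follows.
Let $\val_0^{U,\rho}(\sigma)=|R(\sigma)\cap U|$. For $j\ge1$, let
$\val_j^{U,\rho}(\sigma)$ be the $\rho$-th largest of the numbers
$\val_{j-1}^{U,\rho}(\sigma\cup\{\theta\})$, where $\theta$ ranges over the
literals on vertices of $U$ for which $\sigma\cup\{\theta\}$ is feasible. For
$1\le s\le r^d$, let
$$\Phi_s(U)=\max_{1\le\rho\le|U|}\;\rho\cdot\val_s^{U,\rho}(\emptyset)\;.$$
\end{definition}

The literal $\theta$ may already belong to $\sigma$, so there are always at
least $|U|$ choices for it. For a given $U$, all these numbers can be computed
in polynomial time. By induction on $j$, $\val_j^{U,\rho}(\sigma)$ is
non-increasing in $\rho$, and
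\begin{equation}\label{E-mono}
\val_j^{U,\rho}(\sigma)\;\ge\;|R(\sigma)\cap U|\;.
\end{equation}
Each set $\{(u,\red)\}$ is feasible and forces $u$. Taking $\rho=|U|$, we get
the first of the inequalities
\begin{equation}\label{E-range}
|U|\;\le\;\Phi_s(U)\;\le\;n^2\;.
\end{equation}

A {\em random $(U,\rho,s)$-seed\/} is obtained as follows. Start with
$\sigma=\emptyset$. For $j=s,s-1,\ldots,1$, choose $\theta$ uniformly among the
$\rho$ literals with the largest $\val_{j-1}^{U,\rho}(\sigma\cup\{\theta\})$,
and add it to $\sigma$. The value never decreases along the way, so the final
$\sigma$ is feasible and satisfies
$|R(\sigma)\cap U|\ge\val_s^{U,\rho}(\emptyset)$.

Thus a large $\Phi_s(U)$ provides good seeds. The following lemma shows that a
small $\Phi_S(U)$, for $S>s$, keeps several seeds from conflicting.

\begin{lemma}\label{L-conflict}
Let $S\le r^d$ and $\rho\le|U|$. Let $\theta_1,\theta_2,\ldots$ be a random
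sequence of at most $S$ literals on vertices of $U$. Suppose that, given any
prefix, the probability that the sequence continues with any particular literal
is at most $1/\rho$. Then the set of all the literals in the sequence is
infeasible with probability at most $2S^2(1+\ln n)\,\Phi_S(U)/\rho^2$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_S(U)$ and $\sigma_i=\{\theta_1,\ldots,\theta_i\}$. Let $Z$ be
the maximum of $|R(\sigma_i)\cap U|$ over the feasible $\sigma_i$, $i\ge0$. We
first show that, for every integer $D\ge1$,
\begin{equation}\label{E-tail}
\Pr[Z\ge D]\;\le\;\frac{S\Phi}{\rho D}\;.
\end{equation}
Let $\rho'=\lfloor\Phi/D\rfloor+1$. If $\rho'>|U|$, then $\Phi/D\ge\rho$ and
there is nothing to prove. Otherwise,
$\val_S^{U,\rho'}(\emptyset)\le\Phi/\rho'<D$. Suppose that $i<S$, that
$\sigma_i$ is feasible, and that $\val_{S-i}^{U,\rho'}(\sigma_i)<D$. Then at
most $\rho'-1\le\Phi/D$ choices of $\theta_{i+1}$ give a feasible $\sigma_{i+1}$
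with $\val_{S-i-1}^{U,\rho'}(\sigma_{i+1})\ge D$. So, except with probability
$S\Phi/(\rho D)$, every feasible $\sigma_i$ has
$\val_{S-i}^{U,\rho'}(\sigma_i)<D$. By (\ref{E-mono}) this implies $Z<D$, which
proves (\ref{E-tail}).

Summing over $D\le n$ gives $\E Z\le S(1+\ln n)\Phi/\rho$. Exchanging the colors
in the sequence gives the same bound with $B$ in place of $R$. If $\sigma_i$ is
feasible and $\sigma_{i+1}$ is not, then $\theta_{i+1}$ colors a vertex of
$R(\sigma_i)\cap U$ blue, or a vertex of $B(\sigma_i)\cap U$ red. For each $i$,
the probability of this is therefore at most $2S(1+\ln n)\Phi/\rho^2$. There are
at most $S$ values of $i$.
\end{proof}

\section{The coloring algorithms}
\label{S-alg}

In the terminology of Blum \cite{Blu94}, it is enough to make progress. Suppose
that we can find an independent set of size $\Omega(n^{1-\delta})$, for a fixed
$0<\delta<1$, in every 2-colorable $r$-uniform hypergraph. Give this set a new
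color, remove it together with the edges that meet it, and repeat. Halving the
number of vertices takes $O(n^\delta)$ colors, so $O(n^\delta)$ colors are used
in all. We may assume that $n$ exceeds any given constant. It also suffices that
the {\em expected\/} size is $\Omega(n^{1-\delta})$, since the largest of $n^2$
independent attempts then has at least half that size with high probability.

\medskip\noindent\hrulefill

\noindent{\bf Algorithm {\sc Caps-Or-Round}:}\\[3pt]
{\bf Input:} A 2-colorable 3-uniform hypergraph on $n$ vertices.\\
{\bf Output:} An independent set of expected size
$\Omega(n^{1-\alpha}/\sqrt{\log n})$, where $\alpha=0.1828$.

\begin{enumerate}
\item Compute a vector 2-coloring, and test the conditions of
  Definition~\ref{D-spread}.
\item If (i) or (ii) fails at a vertex $v$, apply Lemma~\ref{L-cap} to the
  offending set, with $b=1/3$ and with $z=-x_v$ or $z=x_v$, respectively. The set
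  has more than $n^{1-\alpha}$ vertices, and the exponent in the lemma is $1$.
\item Otherwise, if (iii) fails at $v$, apply Lemma~\ref{L-cap} with $b=1/4$ and
  $z=x_v$. The exponent in the lemma is $57/64$, and
  $\frac{57}{64}(1-\frac25\alpha)>0.825>1-\alpha$.
\item Otherwise the vector 2-coloring is spread. Round it with threshold
  $\sqrt{2\alpha\ln n}$. Theorem~\ref{T-round} gives the required bound.
\end{enumerate}
\vspace*{-7pt}\noindent\hrulefill\medskip

As $\alpha<0.183$, we have proved:

\begin{theorem}\label{T-three}
There is a randomized polynomial time algorithm that, with high probability,
properly colors any 2-colorable 3-uniform hypergraph on $n$ vertices with
$O(n^{0.183})$ colors.
\end{theorem}

For $r\ge4$ we keep the notation of Section~\ref{S-tools}, and we let
$t=\lceil n^{1/(r-1)-\eps}\rceil$.

\medskip\noindent\hrulefill

\noindent{\bf Algorithm {\sc Merge-Seeds}:}\\[3pt]
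{\bf Input:} A 2-colorable $r$-uniform hypergraph on $n$ vertices, $r\ge4$.\\
{\bf Output:} An independent set, of size at least $t/2$ with probability
$1-o(1)$.

\begin{enumerate}
\item Compute the feasible sets. Let $U=V$ and $s=r^{d-1}$.
\item Start a new {\em phase}. Let $U_0=U$ and $\Phi=\Phi_{rs}(U_0)$. For each
  power of two $\rho\le|U_0|$, open an empty list, and let
  $$m_\rho=\min\Bigl\{t,\Bigl\lceil\frac{n^{-\eps}\Phi}{2\rho}\Bigr\rceil\Bigr\}
  \;,\qquad k_\rho=\lceil t/m_\rho\rceil\;.$$
\item If $\Phi_s(U)<n^{-\eps}\Phi$, abandon the phase. Replace $s$ by $s/r$ and
  go to step~2.
\item Otherwise, round the maximizer in the definition of $\Phi_s(U)$ down to a
  power of two $\rho$. Then
  $\val_s^{U,\rho}(\emptyset)\ge n^{-\eps}\Phi/(2\rho)$, so this integer is at
  least $m_\rho$. Draw a random $(U,\rho,s)$-seed $\sigma$, and choose
  $X\subseteq R(\sigma)\cap U$ of size $m_\rho$. Append $(\sigma,X)$ to the list
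  of $\rho$, and remove $X$ from $U$.
\item If this list has fewer than $k_\rho$ entries, go to step~3.
\item Call a set of at most $r$ entries of this list {\em bad\/} if the union of
  their seeds is infeasible. Discard one entry of each bad set, and output the
  union of the remaining sets $X$. By Lemma~\ref{L-union}, it is independent.
\end{enumerate}
\vspace*{-7pt}\noindent\hrulefill\medskip

\begin{theorem}\label{T-general}
For every fixed $r\ge4$ and $\eps>0$, there is a randomized polynomial time
algorithm that, with high probability, properly colors any 2-colorable
$r$-uniform hypergraph on $n$ vertices with $O(n^{1-1/(r-1)+\eps})$ colors.
\end{theorem}

\begin{proof}
We may assume that $\eps<1/(r-1)$. It is enough to show that {\sc Merge-Seeds}
behaves as stated. As $k_\rho m_\rho<2t$, a phase removes $O(t\log n)$ vertices
from $U$, and so takes polynomial time. It also follows that $|U|\ge n/2$
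throughout the first $d$ phases. By (\ref{E-range}), $\Phi\ge n/2$ in each of
them.

When a phase is abandoned, the value of $\Phi$ in the next phase is the current
$\Phi_s(U)$, which is less than $n^{-\eps}\Phi$. If all the $d$ phases
$s=r^{d-1},\ldots,r,1$ were abandoned, we would end with
$\Phi_1(U)<n^{2-d\eps}\le n^{1-\eps}<n/2$, contrary to (\ref{E-range}). So one
of these phases reaches step~6.

We now count the bad sets. Fix a phase, condition on everything that precedes
it, and fix $\rho$. Write $m=m_\rho$ and $k=k_\rho$. A single seed is feasible,
so there are no bad sets if $k=1$. If $k\ge2$, then $m<t$, and hence
$m\ge n^{-\eps}\Phi/(2\rho)$. Therefore
$$\frac{\Phi}{\rho^2}\;\le\;\frac{4n^{2\eps}m^2}{\Phi}\;\le\;8n^{2\eps-1}m^2\;.$$
Fix at most $r$ of the $k$ positions in the list of $\rho$. Consider the
sequence of literals drawn for the seeds in these positions, in the order in
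which they are drawn. (It stops early if some position is never filled.) It has
at most $rs$ terms. Given the entire history up to the moment it is drawn, each
term is uniform among $\rho$ literals on vertices of $U\subseteq U_0$. So
Lemma~\ref{L-conflict} applies with $U_0$ and $S=rs$, and these positions form a
bad set with probability $O(n^{2\eps-1}m^2\log n)$.

There are at most $k^r$ ways to choose the positions. As $k\le2t/m$ and
$r-1\ge2$, we have $k^{r-1}m^2\le(2t)^{r-1}=O(n^{1-(r-1)\eps})$. The expected
number of bad sets in the list is therefore at most
$$k\cdot O\bigl(n^{-(r-3)\eps}\log n\bigr)\;\le\;
 k\cdot O\bigl(n^{-\eps}\log n\bigr)\;.$$
There are $O(\log n)$ lists in all the phases together. By Markov's inequality
and a union bound, with probability $1-o(1)$ every list has at most $k_\rho/2$
bad sets. The sets $X$ are disjoint, so the output then has at least
$k_\rho m_\rho/2\ge t/2$ vertices.
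\end{proof}

\section{Concluding remarks}
\label{S-concl}

We have no reason to think that our exponents are optimal. The proof of
Theorem~\ref{T-round} looks only at one edge and one further completion of a
pair in it. The recent work on graphs \cite{NT26,MM26,DKYY26} follows walks of
many steps, and combining the two approaches may well lower the exponent for
$r=3$.

\smallskip
The exponent in Theorem~\ref{T-general} still tends to $1$ as $r$ grows. Is
there a constant $\delta>0$ such that $O(n^{1-\delta})$ colors can be achieved
in polynomial time for every fixed $r$? Our algorithm uses only local
consistency, and it is natural to ask what semidefinite hierarchies would add.
Its running time is $n^{O(L)}$ with $L$ exponential in $1/\eps$, and we do not
know whether the $\eps$ can be removed.

\smallskip
The known hardness results remain far from these bounds. Coloring with
$O((\log n)^{1/8})$ colors is quasi-NP-hard for $r=3$ \cite{BKR26}, and coloring
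with $2^{(\log n)^{\Omega(1)}}$ colors is quasi-NP-hard for $r=12$ (Khot and
Saket \cite{KS17}).

\appendix

\section{Proof of Lemma~\ref{L-pin}}
\label{A-pin}

We define functions $K_0,K_1,\ldots,K_k$ of $X$, starting with a constant $K_0$.
Let $\Sigma_j={\rm Cov}(X\mid K_j)$, and let $z_j$ be a unit eigenvector of
$\Sigma_j$ for its largest eigenvalue, chosen as a function of $K_j$. Put
$$K_{j+1}=\bigl(K_j,\;\lfloor k\,z_j\cdot X\rfloor\bigr)\;.$$
The new coordinate is an integer between $-k$ and $k$, so $K_j$ takes at most
$(2k+1)^j$ values.

Fix the value of $K_j$, and compute traces in an orthonormal basis that contains
$z_j$. Given $K_{j+1}$, the product $z_j\cdot X$ lies in an interval of length
$1/k$, so its variance drops from $\|\Sigma_j\|$ to at most $1/k^2$. In every
other direction of the basis, the expected conditional variance does not
increase. Averaging over $K_j$, we get
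$$\E\,{\rm tr}\,\Sigma_{j+1}\;\le\;
 \E\,{\rm tr}\,\Sigma_j-\E\|\Sigma_j\|+\frac1{k^2}\;.$$
As ${\rm tr}\,\Sigma_0\le1$ and ${\rm tr}\,\Sigma_k\ge0$, summing over $j<k$
gives $\sum_{j<k}\E\|\Sigma_j\|\le1+1/k\le2$. Hence $\E\|\Sigma_j\|\le2/k$ for
some $j<k$, and we take $K=K_j$.\qquad\rule{2mm}{2mm}

\end{document}
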